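\documentclass[11pt,british]{amsart}
\usepackage{babel,amssymb,microtype}
\usepackage[colorlinks=true]{hyperref}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\T}{\mathbb{T}}
\newcommand*{\imag}{\mathrm{i}}
\newcommand*{\e}{\mathrm{e}}
\renewcommand*{\d}{\mathrm{d}}
\newcommand*{\ov}{\overline}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Hess}{Hess}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title{Lawson Surfaces and Anosov Flows}
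\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the round $3$-sphere contains closed embedded minimal surfaces whose geodesic flow is Anosov, although every such surface has points of Gauss curvature $+1$. Lawson's surface $\xi_{m,m}$ has no focal points and is Anosov for every $m\geqslant 2$, and $\xi_{m,k}$ is Anosov as soon as $m$ and $k$ both exceed an absolute constant. The first example has genus four, and the genera that occur have density one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\Sigma$ be a closed oriented minimal surface in the unit sphere $S^3$, with induced metric $g$ and principal curvatures $\pm\kappa$, where $\kappa\geqslant 0$. Its Gauss curvature is
\begin{equation}\label{eq:gauss}
K=1-\kappa^2.
\end{equation}
Up to a constant factor, $\kappa$ is the norm of a holomorphic quadratic differential. If the genus is at least two, $\kappa$ therefore has zeros, and there $K=1$. So $\Sigma$ is never negatively curved. Yau asked whether negatively curved closed minimal surfaces exist in spheres of any dimension \cite[Problem~101]{Yau}, and Ancona, Labourie, Roig Sanchis and Toulisse \cite{ALRT} recently found such surfaces in all spheres of large dimension.

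In $S^3$, where the curvature condition is excluded, one can still ask for its main dynamical consequence:
\begin{quote}
\emph{Is there a closed minimal surface in $S^3$ whose geodesic flow is Anosov?}
\end{quote}
The analogous question in a flat $3$-torus is easy, because a non-flat minimal surface there has $K\leqslant 0$ with isolated zeros, so that a criterion of Eberlein \cite{Ebe} applies. In the sphere, the positive curvature around the zeros of $\kappa$ has to be weighed against the negative curvature elsewhere, along every geodesic.

Without minimality the problem has a longer history. Gulliver \cite{Gul} constructed abstract Anosov metrics with discs of positive curvature. Answering a question of Herman, Donnay and Pugh \cite{DP} found closed surfaces in $\R^3$ with Anosov geodesic flow, and Donnay and Visscher \cite{DV} have given an explicit, very large, bound for the genus needed. In $S^3$, Kourganoff \cite{Kou} obtained embedded examples of every genus at least $11$ by approximating dispersing billiards. These constructions shape the surface so as to suit the dynamics. That freedom is not available for minimal surfaces, and we know of no earlier minimal example.

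\subsection{Lawson surfaces}

For positive integers $m,k$, Lawson \cite{Law} constructed a closed embedded minimal surface $\xi_{m,k}\subset S^3$ of genus $mk$. It is obtained by solving the Plateau problem for a geodesic quadrilateral with sides of length $\pi/2$ and angles $\pi/(m+1)$ and $\pi/(k+1)$, and then reflecting the solution repeatedly in its sides. The surfaces $\xi_{m,k}$ and $\xi_{k,m}$ are congruent, and $\xi_{1,1}$ is the Clifford torus. No elementary formula is known for the metric of the others. We control it through the sinh-Gordon equation, which is the form that \eqref{eq:gauss} takes in the flat metric $\kappa g$.

\subsection{Results}

The answer to the question above is yes. We first show:

\begin{introthm}\label{thm:introA}
For every $m\geqslant 2$, the Lawson surface $\xi_{m,m}$ has no focal points and its geodesic flow is Anosov.
\end{introthm}

In particular $\xi_{2,2}$ is an embedded Anosov surface of genus four in $S^3$, which is below the genus reached in \cite{Kou}. The proof has no numerical part. We show that along every geodesic segment of length $\pi/2$ the unit normal turns through a total angle of at least $\pi/2$, and that this excludes focal points by Wirtinger's inequality. The bound on the angle is sharp: it is attained along the great circles used in Lawson's construction.

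Away from the diagonal we lose a symmetry and argue differently:

\begin{introthm}\label{thm:introB}
There is an integer $k_0$ such that the geodesic flow of $\xi_{m,k}$ is Anosov whenever $m,k\geqslant k_0$.
\end{introthm}

No bound on $m/k$ is assumed. It follows that closed embedded minimal surfaces with Anosov geodesic flow exist for a set of genera of natural density one.

These theorems leave the classification incomplete. We have not computed $k_0$, we do not know exactly which $\xi_{m,k}$ are Anosov, and we do not know whether $S^3$ contains a minimal Anosov surface of genus two or three.

\section{Preliminaries}

\subsection{Minimal surfaces in the sphere}

We regard $S^3$ as the unit sphere of $\C^2$. The unit normal $N\colon\Sigma\to S^3$ of an oriented minimal surface satisfies $|\d N(\zeta)|=\kappa|\zeta|$ for all tangent vectors $\zeta$. The second fundamental form is the real part of a holomorphic quadratic differential, the \emph{Hopf differential}. Hence $\kappa g$ is flat where $\kappa\neq 0$, the asymptotic curves are straight for $\kappa g$, and a zero of order $n$ is a cone point of angle $(n+2)\pi$ from which $2(n+2)$ asymptotic rays issue. We refer to \cite{Law} for these facts.

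The \emph{stability operator} and its quadratic form on a domain $\Omega\subset\Sigma$ are
\[
\mathcal L=\Delta_g+2+2\kappa^2,\qquad
\mathcal Q_\Omega(f)=\int_\Omega|\nabla f|^2-(2+2\kappa^2)f^2 .
\]
For every Killing field $Z$ of $S^3$ we have $\mathcal L\langle N,Z\rangle=0$.

\begin{Lemma}\label{lem:max}
Let $D\subset\Sigma$ be a least area disc and let $\Omega\subset D$ be a compact polygon whose complement in $D$ has interior points. If $f$ is smooth on $\Omega$, with $\mathcal Lf=0$ and $f\leqslant 0$ on $\partial\Omega$, then $f\leqslant 0$ on $\Omega$.
\end{Lemma}

\begin{proof}
The form $\mathcal Q_D$ is non-negative on $H^1_0(D)$. The positive part $f^+$, extended by zero, lies in this space and satisfies $\mathcal Q_D(f^+)=0$. If it were non-zero, it would be a first Dirichlet eigenfunction of $D$, and so positive in the whole interior of $D$.
\end{proof}

\subsection{Surfaces of curvature at most one}

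We use Bol's isoperimetric inequality \cite{Bol} (see also \cite{Ban}): a disc with $K\leqslant 1$, area $A$ and piecewise smooth boundary of length $L$ satisfies
\begin{equation}\label{eq:bol}
L^2\geqslant A(4\pi-A).
\end{equation}
Open metric balls are denoted by $B(P,R)$.

\begin{Lemma}\label{lem:cap}
Let $\Sigma$ be a closed surface with $K\leqslant 1$ and let $R\leqslant\pi/2$. Suppose that $B(P,R)$ lies in an open topological disc of area at most $2\pi$. Then the injectivity radius at $P$ is at least $R$, and on $B(P,R)\setminus\{P\}$ the distance $r$ from $P$ satisfies
\[
\Hess r\geqslant\cot r\,(g-\d r\otimes\d r).
\]
\end{Lemma}

\begin{proof}
Suppose the injectivity radius is $\ell<R$. There are no conjugate points at distance less than $\pi$, so Klingenberg's lemma gives a simple geodesic loop of length $2\ell<\pi$ based at $P$. It lies in $B(P,R)$ and hence bounds a disc of area $A\leqslant 2\pi$. This disc has at most one corner, so $A\geqslant\int K\geqslant\pi$ by the Gauss--Bonnet formula. Then \eqref{eq:bol} gives $(2\ell)^2\geqslant 3\pi^2$, a contradiction. The last assertion is the Hessian comparison theorem.
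\end{proof}

The next lemma is a form of the mean value inequality of Bandle and Suzuki \cite{Ban,Suz}.

\begin{Lemma}\label{lem:mean}
If a smooth metric $\e^{2f}|\d w|^2$ on $\{|w|\leqslant s\}$ has curvature at most $1$ and area at most $2\pi$, then $\e^{2f(0)}\leqslant 4/s^2$.
\end{Lemma}

\begin{proof}
Let $A(t)$ and $L(t)$ be the area and perimeter of $\{|w|\leqslant t\}$. By \eqref{eq:bol} and the Cauchy--Schwarz inequality, $A(4\pi-A)\leqslant L^2\leqslant 2\pi tA'$. Thus $t^{-2}A/(4\pi-A)$ is non-decreasing. It tends to $\e^{2f(0)}/4$ as $t\to0$ and is at most $s^{-2}$ at $t=s$.
\end{proof}

\section{Focal points and hyperbolicity}

Throughout this section $(\Sigma,g)$ is a closed oriented surface. Geodesics have unit speed, and $X$ is the geodesic vector field on the unit tangent bundle $S\Sigma$.

\subsection{Two known criteria}

The surface has \emph{no focal points} if, along every geodesic, each non-zero solution of $\ddot J+KJ=0$ with $J(0)=0$ satisfies $J\dot J>0$ for all positive times. We have \cite[\S3]{Ebe}:

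\begin{Theorem}[Eberlein]\label{thm:eberlein}
If $\Sigma$ has no focal points and every geodesic passes through a point of negative curvature, then the geodesic flow is Anosov.
\end{Theorem}

The second criterion allows focal points.

\begin{Theorem}\label{thm:gauge}
If there is a smooth function $p\colon S\Sigma\to\R$ with $K+Xp+p^2<0$, then the geodesic flow is Anosov.
\end{Theorem}

Indeed, this is the case of the geodesic flow in \cite[Theorem~3.3]{MP}, which provides a dominated splitting, and a dominated splitting of a volume preserving flow in dimension three is hyperbolic. One can also apply the quadratic form criterion of \cite{Woj} to $J(\dot J-pJ)$, whose derivative is $(\dot J-pJ)^2-(K+Xp+p^2)J^2$.

\subsection{A criterion in terms of turning}

\begin{Proposition}\label{prop:turning}
Suppose that $K=1-\kappa^2$ for a continuous function $\kappa\geqslant0$, and that
\begin{equation}\label{eq:window}
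\int_0^{\pi/2}\kappa(\gamma(t))\,\d t\geqslant\frac{\pi}{2}
\end{equation}
for every geodesic $\gamma$. Then $\Sigma$ has no focal points.
\end{Proposition}

\begin{proof}
Let $J$ be a non-zero solution of the Jacobi equation along $\gamma$ with $J(0)=0$, and fix $T>0$. Put
\[
\Phi(t)=\int_t^T\kappa(\gamma(s))\,\d s,\qquad Y_1=J\sin\Phi,\qquad Y_2=J\cos\Phi .
\]
These functions are of class $C^1$, and integration by parts gives
\begin{equation}\label{eq:index}
J(T)\dot J(T)=\int_0^T\dot J^2+\kappa^2J^2-J^2
=\sum_{j=1}^2\int_0^T\dot Y_j^2-Y_j^2 .
\end{equation}
Both $Y_j$ vanish at $0$. By \eqref{eq:window}, each has a zero in every closed subinterval of $[0,T]$ of length $\pi$. Moreover $Y_1(T)=0$, and $Y_2$ has a zero within distance $\pi/2$ of $T$. So a component of $\{Y_j\neq0\}$ is of one of two kinds. Either it has length at most $\pi$ and $Y_j$ vanishes at both ends, or it has length at most $\pi/2$ and $Y_j$ vanishes at its left end. In both cases Wirtinger's inequality shows that its contribution to \eqref{eq:index} is non-negative.

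Suppose that \eqref{eq:index} vanishes. Then every component has the maximal length for its kind, so $T\geqslant\pi/2$, and on it $Y_j$ solves $\ddot Y+Y=0$. Since $Y_j$ is $C^1$ and has non-zero derivative at the zeros bounding a component, it follows that $Y_j=c_j\sin t$ on all of $[0,T]$. Hence $\Phi$ is constant on $[0,\pi/2]$, which contradicts \eqref{eq:window}.
\end{proof}

\section{The metric of a Lawson surface}

\subsection{The fundamental disc}

From now on $m\geqslant k\geqslant2$, and we write
\[
\mu=m+1,\qquad\nu=k+1,\qquad P_j=(\e^{\imag\pi j/\nu},0),\qquad Q_j=(0,\e^{\imag\pi j/\mu}).
\]
The geodesic quadrilateral $\Gamma=P_0Q_0P_1Q_1$ has angle $\pi/\mu$ at $P_0,P_1$ and angle $\pi/\nu$ at $Q_0,Q_1$. Its convex hull is the tetrahedron
\[
\mathcal T=\{(z_1,z_2)\in S^3: 0\leqslant\arg z_1\leqslant\pi/\nu,\ 0\leqslant\arg z_2\leqslant\pi/\mu\}.
\]
We use the following results of Lawson \cite[\S\S4 and 6]{Law}. The least area disc $D$ spanning $\Gamma$ is embedded and lies in $\mathcal T$. Its images under the group generated by the half-turns about the sides of $\Gamma$ tile a smooth closed embedded minimal surface $\Sigma=\xi_{m,k}$ of genus $mk$. The vertices of the tiling are the $2\nu$ points $P_j$ and the $2\mu$ points $Q_j$.

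The disc $D$ is invariant under every isometry of $S^3$ that preserves $\Gamma$. We recall the proof in Appendix~\ref{app:sym}. In particular it is invariant under the reflections
\begin{equation}\label{eq:mirrors}
(z_1,z_2)\mapsto(z_1,\e^{\imag\pi/\mu}\ov z_2),\qquad(z_1,z_2)\mapsto(\e^{\imag\pi/\nu}\ov z_1,z_2).
\end{equation}
As in \cite{Kus}, comparison with the union of the geodesic triangles $P_0Q_0Q_1$ and $P_1Q_0Q_1$ gives
\begin{equation}\label{eq:area}
\Area(D)\leqslant2\pi/\mu .
\end{equation}

\subsection{Flat coordinates}

The edges of the tiling are arcs of great circles, hence asymptotic curves. So the Hopf differential vanishes to order at least $\mu-2$ at each $P_j$ and at least $\nu-2$ at each $Q_j$. Since
\[
2\nu(\mu-2)+2\mu(\nu-2)=4mk-4,
\]
these are the exact orders and there are no other zeros. For the flat metric $\kappa g$, the disc $D$ thus has straight sides and four right angles. It is a rectangle, and by \eqref{eq:mirrors} it is a square.

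After rescaling, we identify $D$ with the unit square in the plane of $w=x+\imag y$, so that $P_0,Q_0,P_1,Q_1$ correspond to $0,1,1+\imag,\imag$. We write
\[
g=\e^{2u}|\d w|^2,\qquad\kappa^2g=\e^{2v}|\d w|^2 .
\]
Then $u+v$ is constant and $\kappa=\e^{v-u}$. With $\Delta$ the Euclidean Laplacian, equation \eqref{eq:gauss} and the stability operator become
\begin{equation}\label{eq:sinh}
\Delta u=\e^{2v}-\e^{2u},\qquad\e^{2u}\mathcal L=\Delta+2\e^{2u}+2\e^{2v}.
\end{equation}
Two consequences will be used repeatedly. First, both $\e^{2u}|\d w|^2$ and $\e^{2v}|\d w|^2$ have curvature at most $1$. Second, in polar coordinates $w=\rho\e^{\imag\vartheta}$, the derivatives $u_x$, $u_y$ and $u_\vartheta=xu_y-yu_x$ are annihilated by $\mathcal L$.

The half-turns show that $u$ extends smoothly to $\C\setminus\Z[\imag]$ by even reflection in the sides of the square. By \eqref{eq:mirrors} it is also even across the diagonals. Near $P_0$ there is a holomorphic coordinate $\zeta$ on $\Sigma$ with $w=\zeta^{\mu/2}$, and therefore
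\begin{equation}\label{eq:cone}
u=-(1-2/\mu)\log\rho+f(\zeta)
\end{equation}
with $f$ smooth. The same holds at $Q_0$ with $\nu$ in place of $\mu$.

\subsection{The normal along a side}

Parametrise the side $P_0Q_0$ by arc length as $(\cos r,\sin r)$, $0\leqslant r\leqslant\pi/2$, and let $\kappa_0(r)$ be the value of $\kappa$ there.

\begin{Lemma}\label{lem:side}
For a suitable orientation, along this side
\[
N=(\imag\cos\Theta,-\imag\sin\Theta),\qquad\Theta(r)=\int_0^r\kappa_0 ,
\]
and $\Theta(\pi/2)=\pi/2$.
\end{Lemma}

\begin{proof}
Since $D\subset\mathcal T$, the inward conormal has the form $(\imag\sin\Theta,\imag\cos\Theta)$ with $0\leqslant\Theta\leqslant\pi/2$. The tangent planes at $P_0$ and $Q_0$ are $0\oplus\C$ and $\C\oplus0$, so $\Theta(0)=0$ and $\Theta(\pi/2)=\pi/2$. The formula for $N$ follows. Finally $|\Theta'|=\kappa_0$, which has no zeros in $(0,\pi/2)$, so $\Theta'=\kappa_0$.
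\end{proof}

\subsection{Monotonicity when \texorpdfstring{$m=k$}{m=k}}\label{sec:mono}

Suppose that $m=k$ and put $\omega=\e^{\imag\pi/\mu}$. Then $\Gamma$ is also preserved by the half-turns
\[
\sigma(z_1,z_2)=(z_2,z_1),\qquad\tau(z_1,z_2)=(\omega\ov z_2,\omega\ov z_1).
\]
They act on the square as the reflections in the lines $x=1/2$ and $y=1/2$, respectively. These two lines therefore lie on the Clifford torus $|z_1|=|z_2|$, and $u$ is even across them. Moreover $\kappa_0(r)=\kappa_0(\pi/2-r)$, so that
\begin{equation}\label{eq:quarter}
\Theta(\pi/4)=\int_0^{\pi/4}\kappa_0=\frac{\pi}{4}.
\end{equation}
We shall work on the square $S=[0,1/2]^2$ and the triangle
\[
S'=\{0\leqslant y\leqslant x\leqslant1/2\}.
\]
The Hopf field $Z(z)=\imag z$ supplies a ground state on $S$. Kapouleas and Wiygul \cite{KW} use Killing fields in the same way to study mixed eigenvalue problems on pieces of $\xi_{m,1}$.

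\begin{Lemma}\label{lem:ground}
The function $h=\langle N,Z\rangle$ is non-negative on $S$ and equals $1$ at $P_0$. It vanishes on the side $x=1/2$ and satisfies the Neumann condition on the other three sides of $S$.
\end{Lemma}

\begin{proof}
The line $x=1/2$ lies on the circle $z_1=z_2$, to which $Z$ is tangent, so $h=0$ there. The half-turns about the other three sides are $\tau$ and the maps $(z_1,z_2)\mapsto(\ov z_1,\ov z_2)$ and $(z_1,z_2)\mapsto(\ov z_1,\omega^2\ov z_2)$. They are conjugate linear, so they reverse $Z$. They also reverse $N$. Hence $h$ is even across these sides.

It remains to check the sign, which we do on the rectangle $[0,1/2]\times[0,1]$. On its lower side, Lemma~\ref{lem:side} gives $h=\cos(r+\Theta)$ with $r\leqslant\pi/4$. This is non-negative by \eqref{eq:quarter}, and it equals $1$ at $P_0$. The upper side is the image of the lower side under $\tau$. On the left side, the first reflection in \eqref{eq:mirrors} shows that the normal at $(\cos r,\omega\sin r)$ is $(\imag\cos\Theta,\imag\omega\sin\Theta)$, so $h=\cos(r-\Theta)\geqslant0$. On the right side $h=0$. Now apply Lemma~\ref{lem:max} to $-h$.
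\end{proof}

\begin{Proposition}\label{prop:mono}
We have $u_x\leqslant0$ and $u_y\leqslant0$ on $S\setminus\{0\}$, and $u_\vartheta\leqslant0$ on $S'$.
\end{Proposition}

\begin{proof}
Consider $-\mathcal L$ on the quadrilateral $S\subset\Sigma$, with the Dirichlet condition on $x=1/2$ and the Neumann condition elsewhere. By Lemma~\ref{lem:ground}, $h$ is a non-negative eigenfunction with eigenvalue zero, so it is a first eigenfunction. Thus $\mathcal Q_S\geqslant0$ on the functions that vanish on $x=1/2$, with equality only for multiples of $h$.

We first note that $u_x\leqslant0$ near the origin. By \eqref{eq:cone},
\[
\rho u_\rho=-(1-2/\mu)+O(|\zeta|),\qquad u_{\vartheta\vartheta}=O(|\zeta|).
\]
As $u_\vartheta$ vanishes for $\vartheta=\pi/2$, we have $u_\vartheta=O(|\zeta|\cos\vartheta)$ on $S$. Hence
\[
\rho u_x=\rho u_\rho\cos\vartheta-u_\vartheta\sin\vartheta=\bigl(-(1-2/\mu)+O(|\zeta|)\bigr)\cos\vartheta,
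\]
and $\mu>2$ gives the claim.

Because $u$ is even across all sides of $S$, the function $u_x$ vanishes on the vertical sides and satisfies the Neumann condition on the horizontal ones. Its positive part $u_x^+$ vanishes near the origin. Multiplying $\mathcal Lu_x=0$ by $u_x^+$ and integrating, we get $\mathcal Q_S(u_x^+)=0$. So $u_x^+$ is a multiple of $h$, and this multiple is zero since $h(P_0)=1$. Thus $u_x\leqslant0$, and $u_y\leqslant0$ follows by reflection in the diagonal.

By \eqref{eq:cone}, $u_\vartheta$ is smooth on $S'\subset\Sigma$, including at $P_0$. It vanishes on $y=0$ and on $y=x$, and on $x=1/2$ it equals $u_y/2\leqslant0$. Lemma~\ref{lem:max} completes the proof.
\end{proof}

Let $d\colon\Sigma\to\R$ be the intrinsic distance from the set of vertices of the tiling. The next statement says that, at a given distance from the vertices, $\kappa$ is smallest on the edges.

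\begin{Corollary}\label{cor:profile}
The function $\kappa_0$ is non-decreasing on $[0,\pi/4]$, and on all of $\Sigma$
\[
\kappa\geqslant\kappa_0\bigl(\min\{d,\pi/4\}\bigr).
\]
\end{Corollary}

\begin{proof}
Recall that $\kappa$ is a constant multiple of $\e^{-2u}$. The first assertion thus follows from $u_x\leqslant0$. By symmetry it suffices to prove the second at a point $w=\rho\e^{\imag\vartheta}$ of $S'$.

If $\rho\leqslant1/2$, then $u(s\e^{\imag\vartheta})\leqslant u(s)$ for $0<s\leqslant\rho$. Hence
\[
d(w)\leqslant\int_0^\rho\e^{u(s\e^{\imag\vartheta})}\d s\leqslant\int_0^\rho\e^{u(s)}\d s=:r\leqslant\frac{\pi}{4},
\]
and $\kappa(w)\geqslant\kappa(\rho)=\kappa_0(r)\geqslant\kappa_0(d(w))$. If $\rho>1/2$, we use $u_\rho\leqslant0$ to get $u(w)\leqslant u(\e^{\imag\vartheta}/2)\leqslant u(1/2)$, that is, $\kappa(w)\geqslant\kappa_0(\pi/4)$.
\end{proof}

\subsection{Estimates for general \texorpdfstring{$m$ and $k$}{m and k}}

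We now assume only that $\mu\geqslant\nu\geqslant4$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line. Let $\varrho(w)$ be the Euclidean distance from $w$ to $\Z[\imag]$, and put
\[
w_0=(1+\imag)/2,\qquad\eps=\e^{u(w_0)}.
\]

\begin{Proposition}\label{prop:est}
The following estimates hold.
\begin{enumerate}
\item Where $0<\varrho\leqslant1/2$, we have $c\,\eps\,\varrho^{2/\nu}\leqslant\varrho\,\e^u\leqslant C\eps$.
\item For each $\varrho_0\in(0,1/4]$ there is $c_0>0$, depending only on $\varrho_0$, such that $\kappa\geqslant c_0/\eps$ where $\varrho\geqslant\varrho_0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By its reflection symmetries, $u$ descends to the torus $\T=\C/(1+\imag)\Z[\imag]$, and it is invariant under $w\mapsto\imag w$. The torus consists of two copies of the square. By \eqref{eq:sinh} and \eqref{eq:cone},
\begin{equation}\label{eq:torus}
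\Delta u=\e^{2v}-\e^{2u}-2\pi(1-2/\mu)\delta_0-2\pi(1-2/\nu)\delta_1
\end{equation}
on $\T$. Integrating this and using \eqref{eq:area}, we obtain
\begin{equation}\label{eq:masses}
\int_\T\e^{2u}\leqslant\frac{4\pi}{\mu},\qquad
2\pi\leqslant\int_\T\e^{2v}\leqslant4\pi-\frac{4\pi}{\nu}.
\end{equation}

\emph{Step 1: a gradient bound.} The rotation $w\mapsto\imag w$ moves a point of $\T$ by the distance $\sqrt2\,\varrho(w)$. So the disc of radius $\varrho(w)/2$ about $w$, which embeds in $\T$, is disjoint from its image. By \eqref{eq:masses} its area is at most $2\pi$ for each of our two metrics, and Lemma~\ref{lem:mean} gives
\[
\e^{2u}\leqslant16/\varrho^2,\qquad\e^{2v}\leqslant16/\varrho^2 .
\]
The gradient of the Green function of $\T$ is bounded by $C$ divided by the distance from the pole. The right hand side of \eqref{eq:torus} has total variation at most $C$, and density at most $C/\varrho(w)^2$ on the disc just considered. Splitting the Green representation of $\nabla u(w)$ over this disc and its complement, we find
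\begin{equation}\label{eq:grad}
|\nabla u|=|\nabla v|\leqslant C/\varrho .
\end{equation}
In particular, $u$ and $v$ oscillate by at most $C$ on each circle of radius at most $1/2$ about a lattice point. On $\{\varrho\geqslant\varrho_0\}$ their oscillation is bounded in terms of $\varrho_0$.

\emph{Step 2: the measure $\e^{2v}$ does not concentrate at a vertex.} Fix one of the points $0,1\in\T$, and let $n$ be $\mu$ or $\nu$ accordingly. For $s\leqslant1/2$ let $B_s$ be the Euclidean disc of radius $s$ about this point, and let $\ov u(s)$, $\ov v(s)$ be the averages over $\partial B_s$. Put
\[
M(s)=\int_{B_s}\e^{2v},\qquad Y(s)=s^2\e^{2\ov v(s)},\qquad\ell(s)=s\,\e^{\ov u(s)} .
\]
From \eqref{eq:torus} and \eqref{eq:masses} we get
\begin{align}
\frac{sY'}{Y}&=4-\frac4n+\frac1\pi\int_{B_s}\e^{2u}-\frac M\pi\geqslant4-\frac4\nu-\frac M\pi\geqslant0,\label{eq:Y}\\
\frac{s\ell'}{\ell}&=\frac2n-\frac1{2\pi}\int_{B_s}\e^{2u}+\frac M{2\pi}\in\Bigl[0,\frac2\nu+\frac M{2\pi}\Bigr].\label{eq:ell}
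\end{align}
By Step 1 we also have $cY\leqslant sM'\leqslant CY$.

Let $s_1\leqslant1/2$ be maximal with $M(s_1)\leqslant2\pi$. On $(0,s_1]$, inequality \eqref{eq:Y} gives $sY'\geqslant Y$. Hence $M\leqslant CY$ there, and
\[
\int_0^{s_1}M\,\frac{\d s}{s}\leqslant C\int_0^{s_1}Y\,\frac{\d s}{s}\leqslant CM(s_1)\leqslant C.
\]
If $s_1<1/2$, then $M(s_1)=2\pi$. As $Y$ is non-decreasing, $Y\geqslant c$ on $[s_1,1/2]$, and then $M(1/2)\leqslant4\pi$ forces $s_1\geqslant c$. In either case
\begin{equation}\label{eq:M}
\int_0^{1/2}M\,\frac{\d s}{s}\leqslant C\qquad\text{and}\qquad M(1/2)\leqslant CY(1/2).
\end{equation}

\emph{Step 3: conclusion.} By \eqref{eq:ell} and the first bound in \eqref{eq:M},
\[
c\,s^{2/\nu}\ell(1/2)\leqslant\ell(s)\leqslant\ell(1/2).
\]
By \eqref{eq:grad}, $\ell(1/2)$ is comparable to $\eps$, and $\ell(s)$ is comparable to $s\e^u$ on $\partial B_s$. This proves (1). The second bound in \eqref{eq:M}, at both vertices, combines with \eqref{eq:grad} to give
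\[
2\pi\leqslant\int_\T\e^{2v}\leqslant C\e^{2v(w_0)}.
\]
So $\kappa(w_0)\geqslant c/\eps$, and (2) follows from \eqref{eq:grad}.
\end{proof}

\section{Proof of Theorems \ref{thm:introA} and \ref{thm:introB}}

Both proofs use disjoint balls about the vertices which contain all the positive curvature. For $m=k$ these balls have radius $\pi/4$. In general their radii may be close to $\pi/2$, and we need to know how close.

\subsection{The surfaces \texorpdfstring{$\xi_{m,m}$}{xi(m,m)}}

We keep the notation of \S\ref{sec:mono} and begin by bounding the time that a geodesic spends near the vertices.

\begin{Lemma}\label{lem:time}
For every geodesic $\gamma$ of $\xi_{m,m}$ and every $r\in(0,\pi/4)$, the set
\[
I_r=\{t\in[0,\pi/2]:d(\gamma(t))<r\}
\]
has measure at most $2r$.
\end{Lemma}

\begin{proof}
The lines $x=1/2$ and $y=1/2$ cut each tile into four congruent quarters. The $2\mu$ quarters at a vertex $P$ form a cell. Its interior is a topological disc, of area at most $\pi$ by \eqref{eq:area}, and these interiors are pairwise disjoint. The boundary of the cell lies on the Clifford torus, which is at distance $\pi/4$ from $P$ in $S^3$. So the open cell contains $B(P,\pi/4)$. These balls are thus disjoint, and on each of them $d$ is the distance from the centre. By Lemma~\ref{lem:cap}, the function $F=\cos d(\gamma)$ is smooth and satisfies
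\begin{equation}\label{eq:concave}
\ddot F+F\leqslant0
\end{equation}
while $\gamma$ is in one of the balls.

Suppose first that $I_r$ is an interval. Then $\gamma(I_r)$ lies in one ball. If $[t-l,t+l]\subset I_r$, Sturm comparison applied to \eqref{eq:concave} gives
\[
2\cos r<F(t-l)+F(t+l)\leqslant2F(t)\cos l\leqslant2\cos l,
\]
so $l<r$.

If $I_r$ is not an interval, choose $t_1<t_2$ in different components. By \eqref{eq:concave}, $F$ is concave inside the balls, so $\gamma([t_1,t_2])$ cannot lie in a single ball. Hence $d(\gamma(t))\geqslant\pi/4$ for some $t\in(t_1,t_2)$. Since $d$ is $1$-Lipschitz, the interval of length $\pi/2-2r$ centred at $t$ lies in $[t_1,t_2]$ and misses $I_r$.
\end{proof}

\begin{mainthm}
For every $m\geqslant2$, the Lawson surface $\xi_{m,m}$ has no focal points and its geodesic flow is Anosov.
\end{mainthm}

\begin{proof}
Let $\gamma$ be a geodesic. Since $\kappa_0(0)=0$, Corollary~\ref{cor:profile}, Lemma~\ref{lem:time} and \eqref{eq:quarter} give
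\begin{align*}
\int_0^{\pi/2}\kappa(\gamma(t))\,\d t
&\geqslant\int_0^{\pi/4}\Bigl(\frac\pi2-|I_r|\Bigr)\kappa_0'(r)\,\d r\\
&\geqslant\int_0^{\pi/4}\Bigl(\frac\pi2-2r\Bigr)\kappa_0'(r)\,\d r
=2\int_0^{\pi/4}\kappa_0=\frac\pi2 .
\end{align*}
By Proposition~\ref{prop:turning} there are no focal points.

On $[0,\pi/4]$ the function $\kappa_0$ is non-decreasing, starts at $0$ and has mean value $1$. Thus $\kappa_0(\pi/4)>1$, and $K<0$ wherever $d\geqslant\pi/4$. Every geodesic meets this set, since otherwise $I_r=[0,\pi/2]$ for some $r<\pi/4$, contrary to Lemma~\ref{lem:time}. Theorem~\ref{thm:eberlein} now applies.
\end{proof}

\subsection{Large \texorpdfstring{$m$ and $k$}{m and k}}

For a vertex $P$ of $\xi_{m,k}$, let $\Omega_P$ be the open disc of radius $1/2$ about $P$ in the flat cone metric $|\d w|^2$. These discs are pairwise disjoint. Let $R_P$ be the $g$-distance from $P$ to $\partial\Omega_P$, so that $B(P,R_P)\subset\Omega_P$.

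\begin{Lemma}\label{lem:radii}
If $\nu$ exceeds an absolute constant, then:
\begin{enumerate}
\item for every vertex $P$ we have $\eps<R_P<\pi/2$ and $\tan R_P\leqslant C/(\nu\eps)$, and moreover $\eps\leqslant C/\nu$;
\item $\kappa\geqslant c/\eps$ outside the union of the balls $B(P,R_P-\eps)$;
\item Lemma~\ref{lem:cap} applies to each ball $B(P,R_P)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:est}(1),
\[
R_P\geqslant c\,\eps\int_0^{1/2}s^{2/\nu-1}\d s\geqslant c\,\nu\eps .
\]
If $P'$ is a vertex adjacent to $P$, the edge between them has length $\pi/2$, so $R_P+R_{P'}\leqslant\pi/2$. Hence $\tan R_P\leqslant\cot R_{P'}\leqslant1/R_{P'}$, and (1) follows.

For (2), let $\delta(s)$ be the $g$-distance from $P$ to the flat circle of radius $s\leqslant1/2$ about $P$. A path from $P$ to $\partial\Omega_P$ has to cross this circle, so
\[
R_P\geqslant\delta(s)+c\,\eps\int_s^{1/2}t^{2/\nu-1}\d t .
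\]
The half-turns about the edges at $P$ permute the tiles at $P$ transitively. So each of these tiles contains a point of the circle at distance $\delta(s)$ from $P$. The arc of the circle in one tile has $g$-length at most $C\eps$, again by Proposition~\ref{prop:est}(1). Therefore every point of the circle is within distance
\[
R_P+C\eps-c\,\eps\int_s^{1/2}t^{2/\nu-1}\d t
\]
of $P$. With these values of $c$ and $C$, fix $\varrho_0\leqslant1/4$ such that
\[
\frac c2\log\frac1{2\varrho_0}\geqslant C+2,
\]
and let $\nu$ be so large that $\varrho_0^{2/\nu}\geqslant1/2$. Then all circles with $s\leqslant\varrho_0$ lie in $B(P,R_P-\eps)$. Since $\varrho_0$ is an absolute constant, (2) follows from Proposition~\ref{prop:est}(2).

Finally, $\Omega_P$ is made of at most $2\mu$ quarter discs. Four of them form an embedded disc in $\T$, so each has area at most $\pi/\mu$ by \eqref{eq:masses}. Thus $\Area(\Omega_P)\leqslant2\pi$, which gives (3).
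\end{proof}

This is the situation of Gulliver's examples \cite{Gul}: the positive curvature lies in caps of radius less than $\pi/2$, each surrounded by a collar of strongly negative curvature.

\begin{mainthm}
There is an integer $k_0$ such that the geodesic flow of $\xi_{m,k}$ is Anosov whenever $m,k\geqslant k_0$.
\end{mainthm}

\begin{proof}
We may assume $m\geqslant k$, and we construct a function $p$ as in Theorem~\ref{thm:gauge}. By Lemma~\ref{lem:radii}, for large $\nu$ we have
\begin{equation}\label{eq:negative}
K\leqslant-c/\eps^2
\end{equation}
outside the balls $B(P,R_P-\eps)$. Over the complement of the balls $B(P,R_P)$ we therefore put $p=0$.

Fix a vertex $P$, write $R=R_P$ and let $r$ be the distance from $P$. Choose $\beta>1$ so close to $1$ that $\beta R<\pi/2$ and
\[
b:=\beta\tan\beta R\leqslant C/(\nu\eps).
\]
Let $\chi\colon[0,R]\to[0,1]$ be smooth, equal to $1$ on $[0,R-\eps]$ and to $0$ near $R$, with $|\chi'|\leqslant2/\eps$. Over $B(P,R)$ define
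\[
p=-\psi(r)\,Xr,\qquad\psi(r)=\chi(r)\,\beta\tan\beta r .
\]
Near $P$ this equals $X\log\cos\beta r$, so $p$ is smooth on $S\Sigma$. Writing $a=(Xr)^2\in[0,1]$, we obtain from Lemma~\ref{lem:cap}
\[
K+Xp+p^2\leqslant K+a(\psi^2-\psi')-(1-a)\psi\cot r .
\]
For $r\leqslant R-\eps$ we have $\psi^2-\psi'=-\beta^2$ and $\psi\cot r\geqslant\beta^2$. The right hand side is then at most $1-\beta^2<0$. For $R-\eps\leqslant r<R$, by \eqref{eq:negative} it is at most
\[
-\frac c{\eps^2}+b^2+\frac{2b}{\eps}\leqslant\frac1{\eps^2}\Bigl(-c+\frac C\nu\Bigr),
\]
which is negative once $\nu$ exceeds an absolute constant.
\end{proof}

\section{Examples}

\begin{Example}
The surface $\xi_{2,2}$ has genus four. The product of the half-turns about $P_0Q_0$ and $P_1Q_1$ is multiplication by $\e^{2\pi\imag/3}$, which therefore preserves $\xi_{2,2}$. It generates a free action of $\Z/3\Z$ on $S^3$. The quotient of $\xi_{2,2}$ is an embedded minimal surface of genus two in the lens space $L(3,1)$, and its geodesic flow is Anosov by Theorem~\ref{thm:introA}. No orientable surface of smaller genus has an Anosov geodesic flow.
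\end{Example}

\begin{Example}
By Theorem~\ref{thm:introB}, every integer $mk$ with $m,k\geqslant k_0$ is the genus of a closed embedded minimal surface in $S^3$ with Anosov geodesic flow. For any $n\geqslant k_0$, these include all integers that are at least $nk_0$ and have a prime factor in $[k_0,n]$. The remaining integers have density $\prod(1-1/q)$, the product being over the primes $q\in[k_0,n]$. This tends to $0$ as $n\to\infty$, so the genera that occur have density one.
\end{Example}

\begin{Remark}
By Lemma~\ref{lem:side}, equality holds in \eqref{eq:window} along the edges of every $\xi_{m,m}$. On the Clifford torus, where $\kappa\equiv1$, it holds along all geodesics. So \eqref{eq:window} alone does not imply the Anosov property, and Theorem~\ref{thm:introA} does not extend to $m=1$.
\end{Remark}

\appendix

\section{Symmetries of the Lawson disc}\label{app:sym}

For completeness we show that $D$ inherits the symmetries of $\Gamma$. This is known, and the use of the rotations below is due to Kapouleas and Wiygul \cite{KW}.

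Rotate the coordinates $z_j=x_j+\imag y_j$ so that
\[
\mathcal T=\{|y_j|\leqslant x_j\tan\alpha_j,\ j=1,2\},\qquad\alpha_1=\frac\pi{2\nu},\quad\alpha_2=\frac\pi{2\mu}.
\]
Then $\Gamma$ is the set where both inequalities are equalities. Let $R_t$ be the rotation of the $(x_1,x_2)$-plane by the angle $t$. It preserves $y_1$, $y_2$ and $x_1^2+x_2^2$, so $R_t\Gamma\cap\mathcal T=\emptyset$ for $0<|t|\leqslant\pi$. Also $R_\pi\mathcal T\cap\mathcal T=\emptyset$. The orbits are the fibres of the projection to the $(y_1,y_2)$-plane. This projection maps $\mathcal T$ onto the region
\[
\frac{y_1^2}{\sin^2\alpha_1}+\frac{y_2^2}{\sin^2\alpha_2}\leqslant1,
\]
and it maps $\Gamma$ homeomorphically onto the boundary of that region. So every disc spanning $\Gamma$ in $\mathcal T$ meets every orbit that meets $\mathcal T$.

Let $D'$ be the image of $D$ under an isometry that preserves $\Gamma$, and hence $\mathcal T$. If $D\not\subset D'$, then $D$ meets $R_tD'$ for some $t$ with $0<|t|<\pi$. Choose such a $t$ with $|t|$ maximal. The intersection avoids the boundaries of both discs. Two minimal surfaces through a common interior point either coincide near it or cross there, and a crossing would persist when $t$ is changed slightly. Hence $D\cap R_tD'$ is open and closed in $D$ and misses $\partial D$, which is impossible. So $D\subset D'$, and by symmetry $D=D'$.

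\begin{thebibliography}{99}

\bibitem{ALRT}
\textsc{M.~Ancona, F.~Labourie, A.~Roig Sanchis, J.~Toulisse}, Minimal surfaces with negative curvature in large dimensional spheres, preprint, 2025.

\bibitem{Ban}
\textsc{C.~Bandle}, \emph{Isoperimetric inequalities and applications}, Pitman, Boston, 1980.

\bibitem{Bol}
\textsc{G.~Bol}, Isoperimetrische Ungleichungen f\"ur Bereiche auf Fl\"achen, \emph{Jber. Deutsch. Math.-Verein.} \textbf{51} (1941), 219--257.

\bibitem{DP}
\textsc{V.~Donnay, C.~Pugh}, Anosov geodesic flows for embedded surfaces, \emph{Ast\'erisque} \textbf{287} (2003), 61--69.

\bibitem{DV}
\textsc{V.~Donnay, D.~Visscher}, Construction and upper bound on the minimum genus of an embedded surface with Anosov geodesic flow, arXiv:2607.08439.

\bibitem{Ebe}
\textsc{P.~Eberlein}, When is a geodesic flow of Anosov type?~I, \emph{J. Differential Geom.} \textbf{8} (1973), 437--463.

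\bibitem{Gul}
\textsc{R.~Gulliver}, On the variety of manifolds without conjugate points, \emph{Trans. Amer. Math. Soc.} \textbf{210} (1975), 185--201.

\bibitem{KW}
\textsc{N.~Kapouleas, D.~Wiygul}, The index and nullity of the Lawson surfaces $\xi_{g,1}$, \emph{Camb. J. Math.} \textbf{8} (2020), 363--405.

\bibitem{Kou}
\textsc{M.~Kourganoff}, Embedded surfaces with Anosov geodesic flows, approximating spherical billiards, preprint, 2016.

\bibitem{Kus}
\textsc{R.~Kusner}, Comparison surfaces for the Willmore problem, \emph{Pacific J. Math.} \textbf{138} (1989), 317--345.

\bibitem{Law}
\textsc{H.~B. Lawson}, Complete minimal surfaces in $S^3$, \emph{Ann. of Math. (2)} \textbf{92} (1970), 335--374.

\bibitem{MP}
\textsc{T.~Mettler, G.~P. Paternain}, Vortices over Riemann surfaces and dominated splittings, \emph{Ergodic Theory Dynam. Systems} \textbf{42} (2022), 1781--1806.

\bibitem{Suz}
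\textsc{T.~Suzuki}, Global analysis for a two-dimensional elliptic eigenvalue problem with the exponential nonlinearity, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{9} (1992), 367--397.

\bibitem{Woj}
\textsc{M.~P. Wojtkowski}, Magnetic flows and Gaussian thermostats on manifolds of negative curvature, \emph{Fund. Math.} \textbf{163} (2000), 177--191.

\bibitem{Yau}
\textsc{S.-T. Yau}, Problem section, in \emph{Seminar on Differential Geometry}, Ann. of Math. Stud. \textbf{102}, Princeton Univ. Press, 1982, pp.~669--706.

\end{thebibliography}
\end{document}
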